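\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=2cm,right=2cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\hU}{\widehat U}
\newcommand{\tU}{\widetilde U}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Critical problems in dimension six]{Infinitely many solutions for the critical Choquard and Brezis--Nirenberg problems in dimension six without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\R^6$ be an arbitrary smooth bounded domain. We prove that, for almost every $\lambda>0$, each of the critical equations
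$$
-\Delta u=\lambda u+\big(|x|^{-4}\ast|u|^2\big)u,\qquad -\Delta u=\lambda u+|u|u
$$
has infinitely many solutions in $H^1_0(\Omega)$. Their energies tend to infinity and their $L^2$ norms tend to zero. The compactness theorem of Devillanova and Solimini, which gives infinitely many solutions of the Brezis--Nirenberg problem for $N\ge7$, fails in this dimension. We use instead long chains of bubbles with alternating signs to produce min-max values that are almost independent of $\lambda$. The monotonicity trick and a local Poho\v{z}aev identity then give small nontrivial solutions. The proof allows a potential, and covers all $N\ge4$ and all kernels $|x|^{-\mu}$ with $N-2\le\mu<N$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

The Choquard equation
\begin{equation}\label{cho}
-\Delta u+V(x)u=\big(|x|^{-\mu}\ast|u|^p\big)|u|^{p-2}u
\end{equation}
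goes back to Pekar's model of the polaron. Its variational theory starts with Lieb \cite{Li1} and is surveyed in \cite{MV}. The admissible exponents are dictated by the Hardy--Littlewood--Sobolev inequality, whose sharp form we shall need.

\begin{Prop}[\cite{Li2}]\label{HLS}
Let $0<\mu<N$ and $t=\frac{2N}{2N-\mu}$. For $f,h\in L^t(\R^N)$,
$$
\Big|\int_{\R^N}\int_{\R^N}\frac{f(x)h(y)}{|x-y|^\mu}\,dx\,dy\Big|\le C(N,\mu)|f|_{L^t}|h|_{L^t}.
$$
The best constant is attained at $f=h=(1+|x|^2)^{-(2N-\mu)/2}$.
\end{Prop}

Thus $2^*_\mu=\frac{2N-\mu}{N-2}$ plays for \eqref{cho} the role that $2^*=\frac{2N}{N-2}$ plays for local equations. On a bounded domain, the symmetric mountain pass theorem gives infinitely many solutions below these exponents. A basic question is whether this remains true at the critical exponent, where compactness is lost.

Symmetry is one way to answer such questions. Wei and Yan \cite{WY} introduced the use of the number of bubbles as a large parameter, the bubbles being placed at the vertices of a regular polygon. Chen, Wei and Yan \cite{CWY} and Peng, Wang and Yan \cite{PWY} treated critical Schr\"odinger equations in $\R^N$ in this way. Gao, Moroz, Yang and Zhao \cite{GMYZ} developed the method for \eqref{cho} in $\R^6$ with $\mu=4$ and $p=2$. They found infinitely many solutions when $V=V(|x'|,x'')\ge0$ is axisymmetric and $r^2V(r,x'')$ has a topologically nontrivial critical point. Our starting point is the question of what can be said for this nonlinearity when no symmetry is available.

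On a smooth bounded domain $\Omega\subset\R^N$, the model for this question is the problem of Brezis and Nirenberg \cite{BN},
\begin{equation}\label{BN}
-\Delta u=\lambda u+|u|^{2^*-2}u\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega .
\end{equation}
Infinitely many solutions were obtained by Cerami, Solimini and Struwe \cite{CSS} in balls for $N\ge7$, by Fortunato and Jannelli \cite{FJ} in rotationally symmetric domains for $N\ge4$, and by Sun, Wei and Yang \cite{SWY} in the three-dimensional ball. Devillanova and Solimini \cite{DS} proved that for $N\ge7$ there are infinitely many solutions in every domain and for every $\lambda>0$; see also \cite{SZ}. Their proof rests on the compactness of bounded sets of solutions of approximating problems. This compactness fails in low dimensions. In particular, for $N=6$ there are families of solutions with bounded energy that blow up as $\lambda$ tends to a positive limit \cite{ABP,PV}; see \cite{CP,LVWW} for recent work on this phenomenon. For general domains and $N\le6$ the literature provides a finite number of solutions, for instance at least $(N+1)/2$ pairs when $N\ge4$ and $\lambda$ is not an eigenvalue \cite{CW}. The Choquard version of \eqref{BN} was introduced by Gao and Yang \cite{GY}, and the approach of \cite{DS} was adapted to Choquard nonlinearities in \cite{He}.

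The purpose of this paper is to obtain infinitely many solutions on an arbitrary domain in dimension six, both for the nonlinearity of \cite{GMYZ} and for that of \eqref{BN}. We consider
\begin{align}
-\Delta u+V(x)u&=\lambda u+\big(|x|^{-4}\ast|u|^2\big)u,&& u\in H^1_0(\Omega),\label{C6}\\
-\Delta u+V(x)u&=\lambda u+|u|u,&& u\in H^1_0(\Omega).\label{L6}
\end{align}
Functions on $\Omega$ are always extended by zero. Our main result is the following.

\begin{thm}\label{T1}
Let $\Omega\subset\R^6$ be a smooth bounded domain and let $V\in C^1(\overline\Omega)$. For almost every $\lambda>\max V$, each of the problems \eqref{C6} and \eqref{L6} has a sequence of solutions whose energies tend to $+\infty$. In particular, for $N=6$ problem \eqref{BN} has infinitely many solutions for almost every $\lambda>0$.
\end{thm}

Nothing is assumed about the symmetry, convexity or topology of $\Omega$, or about the critical points of $V$. We have not found in the literature a result giving infinitely many solutions of either problem on a general domain of $\R^6$, even for one value of $\lambda$. We do not know whether the exceptional null set is empty.

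Theorem \ref{T1} is a case of a more precise statement about
\begin{equation}\label{P}
-\Delta u+V(x)u=\lambda u+g(u),\qquad u\in H^1_0(\Omega),
\end{equation}
where $g$ is one of the two nonlinearities
$$
\text{(L)}\quad g(u)=|u|^{2^*-2}u,\qquad\qquad
\text{(C)}\quad g(u)=\big(|x|^{-\mu}\ast|u|^{2^*_\mu}\big)|u|^{2^*_\mu-2}u,\quad N-2\le\mu<N.
$$

\begin{thm}\label{T2}
Let $N\ge4$, let $\Omega\subset\R^N$ be a smooth bounded domain, let $V\in C^1(\overline\Omega)$, and let $g$ be given by {\rm(L)} or {\rm(C)}. For almost every $\lambda>\max V$, problem \eqref{P} has a sequence of solutions $u_j$ such that
$$
\int_\Omega u_j^2\to0,\qquad\int_\Omega|\nabla u_j|^2\to\infty .
$$
The energies of the $u_j$ tend to $+\infty$.
\end{thm}

Let us describe the main difficulty. Min-max solutions of subcritical approximations may blow up, and their weak limits could belong to a fixed finite set of solutions. Their energies do not rule this out, because the energies of sign-changing bubbles are unknown. We make no attempt to prevent blow-up. Instead we distinguish the weak limits by their $L^2$ norms, which pass to the limit and are controlled by the derivative of the min-max value in $\lambda$.

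We therefore need min-max values that hardly depend on $\lambda$. Consider $k$ bubbles of the same scale on a straight line, with alternating signs. Their total interaction is repulsive, whatever the spacing. To fit into $\Omega$ they must be so concentrated that their sum is small in $L^2$. Up to an error that vanishes as $k\to\infty$, such chains form a barrier at $k$ times the energy of one bubble. When $k$ is a power of two, this barrier links modulo two with a compact family of $k$ almost noninteracting bubbles. The resulting min-max value is almost constant in $\lambda$, so its derivative is small for most $\lambda$. Finally, a local Poho\v{z}aev identity shows that the weak limits are not zero.

Several ingredients are borrowed. Topological arguments with many bubbles go back to Bahri and Coron \cite{BC}, and alternating rings occur in \cite{FJ,SWY}. The manifolds of Section 3 are the iterated wreath products of spheres familiar from Gromov's waist theorem \cite{Gr} and from the topology of configuration spaces. Differentiating a min-max value is the monotonicity trick of Struwe \cite{St} and Jeanjean \cite{Je}. Subcritical approximation combined with a Poho\v{z}aev identity centred outside the domain is used in \cite{DS}.

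In Section 2 we estimate the energy near an alternating chain, uniformly in the number of bubbles. Section 3 contains the linking and the min-max procedure. In Section 4 we establish the local Poho\v{z}aev identity and prove the theorems.

\section{Preliminary results}

We write $q=2^*$, and we put $p=q$ in case (L) and $p=2^*_\mu$ in case (C). The scalar product of $D^{1,2}(\R^N)$ is $\langle u,v\rangle=\int\nabla u\cdot\nabla v$, its norm is $\|\cdot\|$, and $|\cdot|_s$ is the $L^s$ norm. Let
$$
U(x)=[N(N-2)]^{\frac{N-2}4}(1+|x|^2)^{-\frac{N-2}2},\qquad -\Delta U=U^{q-1},\qquad A=\|U\|^2=|U|_q^q .
$$
In case (C), the Euler--Lagrange equation of Proposition \ref{HLS} shows that $|x|^{-\mu}\ast U^p$ is a multiple of $U^{q-p}$. After multiplying the unknown in \eqref{P} by a constant, we may replace $|x|^{-\mu}$ by the multiple $K$ of it for which $K\ast U^p=U^{q-p}$. With $D(f,h)=\int(K\ast f)h$, Proposition \ref{HLS} gives
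\begin{equation}\label{sharp}
D(|u|^p,|u|^p)\le A\big(|u|_q^q/A\big)^{2p/q}.
\end{equation}
In this case our assumptions imply $p>1$, $q-p\ge1$ and $2(p-1)\le q$.

Set $G(u)=\frac1q|u|_q^q$ in case (L) and $G(u)=\frac1{2p}D(|u|^p,|u|^p)$ in case (C), and
$$
E(u)=\frac12\|u\|^2-G(u),\qquad\beta=E(U)>0,\qquad J_\lambda(u)=E(u)-\frac12\int_\Omega(\lambda-V)u^2 .
$$
The functional $J_\lambda$ on $H^1_0(\Omega)$ is the energy of \eqref{P}.

For $z=(\xi,\delta)\in\HH=\R^N\times(0,\infty)$ let
$$
T_z\varphi(x)=\delta^{-\frac{N-2}2}\varphi\Big(\frac{x-\xi}\delta\Big),\qquad U_z=T_zU .
$$
The rule $T_zT_y=T_{zy}$ makes $\HH$ a group with identity $\mathbf o=(0,1)$. We write $z\to\infty$ if $z$ leaves every compact subset of $\HH$. In that case $T_z\varphi\rightharpoonup0$.

Let $Z_0,\dots,Z_{N+1}$ be an orthonormal basis of the span of $U$, $\partial_1U,\dots,\partial_NU$ and $x\cdot\nabla U+\frac{N-2}2U$. Then $|\Delta Z_l|\le CU^{q-1}$. This span is the sum of the first two eigenspaces of $-\Delta\varphi=\nu U^{q-2}\varphi$, and the first three eigenvalues are $1$, $q-1$ and $(q-1)\frac{N+4}N$; see \cite{BE}. Hence
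\begin{equation}\label{gap}
(q-1)\int U^{q-2}\varphi^2\le\frac N{N+4}\|\varphi\|^2+(q-1)\sum_l\langle\varphi,Z_l\rangle^2,\qquad\varphi\in D^{1,2}(\R^N).
\end{equation}

A \emph{chain} of length $k\ge2$ is a tuple $\z=(z_1,\dots,z_k)\in\HH^k$ of the form
$$
z_i=(\xi_i,\delta),\qquad\xi_i=(s_i,\xi')\in\R\times\R^{N-1},\qquad s_1<\dots<s_k .
$$
Chains form a manifold $\mathcal C_k$ of dimension $k+N$. For a chain we write $U_i=U_{z_i}$, $Z_{i,l}=T_{z_i}Z_l$, $d_{ij}=|s_i-s_j|/\delta$ and
$$
\sigma_\z=\sum_{i=1}^k(-1)^iU_i,\qquad I=I(\z)=\sum_{i=1}^{k-1}d_{i,i+1}^{2-N},\qquad\hU=\max_iU_i,\qquad\tU=\sum_iU_i-\hU .
$$
Let $\Sigma_i$ be the slab of points for which $\xi_i$ is the nearest centre, so that $\hU=U_i$ on $\Sigma_i$. Jensen's inequality gives $d_{i,i+l}^{2-N}\le l^{1-N}\sum_{j=i}^{i+l-1}d_{j,j+1}^{2-N}$. Therefore
\begin{equation}\label{jensen}
\sum_id_{i,i+l}^{2-N}\le l^{2-N}I,\qquad\sum_{i\ne j}d_{ij}^{2-N}\le4I,\qquad d_{1k}^{2-N}\le(k-1)^{1-N}I .
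\end{equation}
We also recall that, for some $b=b(N)>0$,
\begin{equation}\label{bij}
b_{ij}:=\langle U_i,U_j\rangle=\int U_i^{q-1}U_j=(b+o(1))\,d_{ij}^{2-N}\qquad\text{as }d_{ij}\to\infty .
\end{equation}

All constants in this section depend only on $N$ and $\mu$. In particular they do not depend on $k$. The statements are invariant under translations and dilations, so in the proofs we take $\delta=1$ and $\xi'=0$.

\begin{lem}\label{coer}
There is $\eps_0\in(0,4^{2-N})$ such that, for every chain with $I\le\eps_0$ and every $\varphi\in D^{1,2}(\R^N)$,
$$
(q-1)\int\hU^{q-2}\varphi^2\le\frac{N+2}{N+4}\|\varphi\|^2+C\sum_{i,l}\langle\varphi,Z_{i,l}\rangle^2 .
$$
\end{lem}

\begin{proof}
Write $x=(x_1,x')$. Since $N-1\ge3$, Hardy's inequality in $x'$ gives $\int|x'|^{-2}\varphi^2\le4\|\varphi\|^2$. Fix $R>2$. If $\eps_0$ is small, the balls $B_{R^2}(\xi_i)$ are disjoint. Let $\chi_i$ be $1$ in $B_R(\xi_i)$, $0$ outside $B_{R^2}(\xi_i)$, and $2-\log|x-\xi_i|/\log R$ in between. Then $|\nabla\chi_i|\le(|x'|\log R)^{-1}$, and so
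$$
\sum_i\|\chi_i\varphi\|^2\le\Big(1+\frac2{\log R}\Big)^2\|\varphi\|^2 .
$$
By the Cauchy--Schwarz inequality,
$$
\langle(1-\chi_i)\varphi,Z_{i,l}\rangle^2\le C\Big(\int_{|x-\xi_i|>R}U_i^{q-1}|\varphi|\Big)^2\le\frac CR\int\frac{\varphi^2}{(1+|x-\xi_i|)^{N+3}} .
$$
As $\sum_i(1+|x-\xi_i|)^{-N-3}\le C|x'|^{-2}$, the sum of these terms is at most $CR^{-1}\|\varphi\|^2$. Outside the balls $B_R(\xi_i)$ we have $\hU^{q-2}\le CR^{-2}|x'|^{-2}$. Applying \eqref{gap}, centred at $\xi_i$, to $\chi_i\varphi$ and summing over $i$, we find
$$
(q-1)\int\hU^{q-2}\varphi^2\le\Big[\frac N{N+4}\Big(1+\frac2{\log R}\Big)^2+\frac CR\Big]\|\varphi\|^2+C\sum_{i,l}\langle\varphi,Z_{i,l}\rangle^2 .
$$
It remains to take $R$ large.
\end{proof}

\begin{lem}\label{tail}
Let $\gamma=\frac{N-1}{N-2}$. If $I\le\eps_0$, then
$$
|\tU|_q^2\le CI,\qquad\int\big(\hU^{q-2}\tU^2+\hU\tU^{q-1}\big)\le CI^\gamma .
$$
\end{lem}

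\begin{proof}
Let $r_i=\frac12\min_{j\ne i}d_{ij}$, and let $\overline U_i$ be the minimum of $U_i$ and its value on $\partial B_{r_i}(\xi_i)$. Then $\overline U_i=U_i$ outside $\Sigma_i$, so $\tU\le\sum_i\overline U_i$. We have $\|\overline U_i\|^2\le Cr_i^{2-N}$. Since $\overline U_j$ and $U_i$ are superharmonic,
$$
\langle\overline U_i,\overline U_j\rangle\le\langle U_i,\overline U_j\rangle\le b_{ij}\qquad(i\ne j).
$$
Thus $\|\sum_i\overline U_i\|^2\le CI$ by \eqref{jensen} and \eqref{bij}, and Sobolev's inequality gives the first estimate.

On $\Sigma_i$ we have $|x-\xi_j|\ge d_{ij}/2$. Hence $\tU\le C\varrho_i$ there, where $\varrho_i=\sum_{j\ne i}d_{ij}^{2-N}$. For $s\in\{2,q-1\}$ we have $\gamma\le s\le q$, so that $\hU^{q-s}\tU^s\le\tU^q+\hU^{q-\gamma}\tU^\gamma$. The function $U^{q-\gamma}$ is integrable. The second integral is therefore at most $CI^{q/2}+C\sum_i\varrho_i^\gamma\le CI^\gamma$.
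\end{proof}

For $u\in D^{1,2}(\R^N)$ and a chain $\z$ we put
$$
v=u-\sigma_\z,\qquad X=X(u,\z)=I(\z)+\|v\|^2 ,
$$
and we define $w$ by $w=(-1)^iu-U_i$ on $\Sigma_i$. Since $|w|\le|v|+\tU$, Lemma \ref{tail} gives
\begin{equation}\label{w}
|w|_q^2\le C_1X\qquad\text{if }X\le\eps_0 .
\end{equation}
Below, $o(X)$ denotes a quantity whose ratio to $X$ tends to zero as $X\to0$, uniformly in $k$, $\z$ and $u$.

\begin{Prop}\label{chain}
There is $c_0>0$ such that, if $\langle v,Z_{i,l}\rangle=0$ for all $i$ and $l$, then
$$
E(u)\ge k\beta+c_0I+\frac12\|v\|^2-\frac{q-1}2\int\hU^{q-2}v^2-o(X).
$$
\end{Prop}

\begin{proof}
Put $\mathcal I=\sum_{i<j}(-1)^{i+j}b_{ij}$. By orthogonality,
\begin{equation}\label{kin}
\tfrac12\|u\|^2=\tfrac12kA+\mathcal I+\tfrac12\|v\|^2 .
\end{equation}
We expand $A_i:=\int_{\Sigma_i}|u|^q=\int_{\Sigma_i}|U_i+w|^q$, using that for each $\eta>0$
$$
\Big||1+t|^q-1-qt-\frac{q(q-1)}2t^2\Big|\le\eta t^2+C_\eta|t|^q,\qquad t\in\R .
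$$
For the terms of order zero, $\sum_i\int_{\Sigma_i^c}U_i^q\le|\tU|_q^q=o(X)$. For the linear terms, orthogonality gives
$$
\int_{\Sigma_i}U_i^{q-1}w=\sum_{j\ne i}(-1)^{i+j}b_{ij}-\int_{\Sigma_i^c}U_i^{q-1}\big((-1)^iu-U_i\big).
$$
By Lemma \ref{tail}, the absolute values of the last integrals add up to at most $\int\tU^{q-1}(|v|+\tU+\hU)=o(X)$. For the quadratic terms, Lemmas \ref{coer} and \ref{tail} give
$$
\int\hU^{q-2}w^2\le\int\hU^{q-2}v^2+o(X)\le CX .
$$
Finally $|w|_q^q=o(X)$ by \eqref{w}. Since $\eta$ is arbitrary,
\begin{equation}\label{Ai}
\sum_i|A_i-A|\le CX,\qquad\frac1q\sum_i(A_i-A)\le2\mathcal I+\frac{q-1}2\int\hU^{q-2}v^2+o(X).
\end{equation}

We claim that, with $\theta=\frac{N-2}{N+2}$,
\begin{equation}\label{G}
G(u)\le kG(U)+\frac1q\sum_i(A_i-A)+\theta\sum_{i<j}b_{ij}+o(X).
\end{equation}
This is clear in case (L). In case (C) let $f_i=|u|^p\mathbf 1_{\Sigma_i}$. By \eqref{sharp},
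$$
\frac1{2p}D(f_i,f_i)\le\frac A{2p}\Big(\frac{A_i}A\Big)^{2p/q}\le G(U)+\frac1q(A_i-A)+C(A_i-A)^2,
$$
and $\sum_i(A_i-A)^2\le CX^2$. For the other terms we use $f_i\le(1+\eta)U_i^p+C_\eta|w|^p\mathbf 1_{\Sigma_i}$. Since $K\ast U_i^p=U_i^{q-p}$ and $q-p\ge1$,
$$
\sum_{i\ne j}D(f_i,f_j)\le(1+\eta)^2\sum_{i\ne j}\int U_i^{q-p}U_j^p+C_\eta\int\tU^{q-p}|w|^p+C_\eta|w|_q^{2p}.
$$
The last two terms are at most $C_\eta(X^{q/2}+X^p)$. If $\mu=N-2$, then $\int U_i^{q-p}U_j^p=b_{ij}$ and $1/p=\theta$. If $\mu>N-2$, then
$$
\int U_i^{q-p}U_j^p\le C(K\ast U_j^p)(\xi_i)\le Cd_{ij}^{-\mu},
$$
and the sum of these terms is $o(X)$. This proves \eqref{G}.

Combining \eqref{kin}, \eqref{Ai} and \eqref{G}, we obtain
$$
E(u)\ge k\beta-\sum_{i<j}\big((-1)^{j-i}+\theta\big)b_{ij}+\frac12\|v\|^2-\frac{q-1}2\int\hU^{q-2}v^2-o(X).
$$
The pairs with $j-i$ odd contribute positively, and among them we keep only those with $j-i=1$. By \eqref{jensen} and \eqref{bij}, the contribution of all pairs is at least
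$$
b\Big[(1-\theta)-(1+\theta)\sum_{l\ge1}(2l)^{2-N}\Big]I-o(X).
$$
The bracket is positive, because $\sum_{l\ge1}(2l)^{2-N}<2^{3-N}\le\frac2N=\frac{1-\theta}{1+\theta}$ for $N\ge4$.
\end{proof}

\section{Linking and the min-max procedure}

Fix $\lambda_*>\max V$ which is not a Dirichlet eigenvalue of $-\Delta+V$. It suffices to prove Theorem \ref{T2} for almost every $\lambda$ near $\lambda_*$. Constants may now depend on $\Omega$, $V$ and $\lambda_*$.

Let $(\varphi_j)$ be an orthonormal basis of $H^1_0(\Omega)$ with
$$
-\Delta\varphi_j=\nu_j(\lambda_*-V)\varphi_j,\qquad0<\nu_1\le\nu_2\le\cdots\to\infty .
$$
No $\nu_j$ equals $1$. Let $m\ge0$ be the number of $\nu_j<1$, and put
$$
H^-=\operatorname{span}\{\varphi_1,\dots,\varphi_m\},\qquad\kappa=\min\Big\{\frac1{N+4},\ \inf_j|1-\nu_j^{-1}|\Big\}>0 .
$$
We choose a compact interval $\Lambda\subset(\max V,\infty)$, centred at $\lambda_*$ and free of eigenvalues of $-\Delta+V$, such that
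\begin{equation}\label{Lam}
|\lambda-\lambda_*|\,|\varphi|_2^2\le\frac\kappa2\|\varphi\|^2\qquad\text{for }\lambda\in\Lambda,\ \varphi\in H^1_0(\Omega).
\end{equation}
Then $J_\lambda(e)\le-\frac\kappa4\|e\|^2$ for $e\in H^-$ and $\lambda\in\Lambda$. Let $\Pi$ be the orthogonal projection of $D^{1,2}(\R^N)$ onto $H^1_0(\Omega)$. The maximum principle gives $0\le\Pi U_z\le U_z$.

Define $\Phi:H^1_0(\Omega)\times\mathcal C_k\to\R^{(N+2)k+m}$ by
$$
\Phi(u,\z)=\Big(\big(\langle u-\sigma_\z,Z_{i,l}\rangle\big)_{i,l},\ \big(\langle u,\varphi_j\rangle\big)_{j\le m}\Big).
$$

\begin{lem}\label{lower}
There are $\eps_1\in(0,\eps_0)$, $c_1>0$ and positive numbers $\eta_k\to0$ such that, for large $k$,
$$
J_\lambda(u)\ge k\beta+c_1X(u,\z)-\eta_k
$$
whenever $\lambda\in\Lambda$, $u\in H^1_0(\Omega)$, $\z\in\mathcal C_k$, $\Phi(u,\z)=0$ and $X(u,\z)\le\eps_1$.
\end{lem}

\begin{proof}
Consecutive centres are at distance at least $4\delta$, so $B_\delta(\xi_i)\subset\Sigma_i$. If this ball did not meet $\Omega$, we would have $w=-U_i$ on it, which contradicts \eqref{w} for small $\eps_1$. Hence $4\delta\le s_k-s_1\le\operatorname{diam}\Omega+2\delta$, and so $s_k-s_1\le2\operatorname{diam}\Omega$. The last inequality in \eqref{jensen} now gives
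$$
\delta\le Ck^{-\frac{N-1}{N-2}},\qquad\text{and thus}\qquad k^2\delta^2|\log\delta|\to0 .
$$
Since $N\ge4$, we have $\int_\Omega(U_i^2+U_i^{q-2})\le C\delta^2|\log\delta|$. Write $o_k(1)$ for quantities that tend to zero as $k\to\infty$, uniformly in $\lambda$, $u$ and $\z$. Then
\begin{equation}\label{small}
|\Pi\sigma_\z|_2+\int_\Omega\hU^{q-2}+k\delta^{N-2}=o_k(1).
\end{equation}

Put $v_j=\langle v,\varphi_j\rangle$. For $j\le m$ we have $v_j=-\nu_j\int_\Omega(\lambda_*-V)\varphi_j\Pi\sigma_\z=o_k(1)$. Fix $m'\ge m$ with $\nu_{m'+1}\ge N+4$, and let $\bar v=\sum_{j\le m'}v_j\varphi_j$. As $u=\Pi v+\Pi\sigma_\z$,
$$
\int_\Omega(\lambda_*-V)u^2=\sum_j\frac{v_j^2}{\nu_j}+o_k(1)\le\sum_{j\le m'}\frac{v_j^2}{\nu_j}+\frac{\|v-\bar v\|^2}{N+4}+o_k(1).
$$
We have $|\bar v|_\infty\le C$, and hence $|\langle\bar v,Z_{i,l}\rangle|\le C\delta^{(N-2)/2}$. Lemma \ref{coer}, applied to $v-\bar v$, and \eqref{small} give
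$$
(q-1)\int\hU^{q-2}v^2\le\frac{N+2}{N+4}\|v-\bar v\|^2+o_k(1).
$$
Since $\|v\|^2=\sum_{j\le m'}v_j^2+\|v-\bar v\|^2$, it follows that
$$
\|v\|^2-(q-1)\int\hU^{q-2}v^2-\int_\Omega(\lambda_*-V)u^2\ge\kappa\|v\|^2-o_k(1).
$$
By Proposition \ref{chain} and by \eqref{Lam} applied to $\Pi v$,
$$
J_\lambda(u)\ge k\beta+c_0I+\frac\kappa4\|v\|^2-o(X)-o_k(1).
$$
The term $o(X)$ is uniform in $k$, so it is absorbed when $\eps_1$ is small.
\end{proof}

We now fix the size of the barrier. The map
$$
\Xi(t,y)=\big(\langle tU_y-U,Z_l\rangle\big)_l\in\R^{N+2},\qquad(t,y)\in\R\times\HH,
$$
vanishes at $(1,\mathbf o)$ and has an invertible differential there. Let $\mathcal W$ be a closed ball about $(1,\mathbf o)$, of radius less than $1/2$, in which $\Xi$ has no other zero. We fix $\eps\in(0,\eps_1]$, independent of $k$, with the following two properties.
\begin{itemize}
\item[(a)] If $X(u,\z)\le\eps$, then $|\langle u,U_{z_i}\rangle|\ge A/2$ for all $i$.
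\item[(b)] If $t\in[\frac12,\frac32]$ and $|\pm tU_y-U|^2_{L^q(B_1(0))}\le C_1\eps$, then the sign is $+$ and $(t,y)$ is an interior point of $\mathcal W$.
\end{itemize}
For small $\eps$, (a) follows from \eqref{jensen} and \eqref{bij}. Property (b) follows by compactness: $U_y\rightharpoonup0$ as $y\to\infty$, and $tU_y=U$ on $B_1(0)$ only for $(t,y)=(1,\mathbf o)$. Put
\begin{align*}
\B_k&=\{u\in H^1_0(\Omega):\ \Phi(u,\z)=0\text{ and }X(u,\z)\le\eps\text{ for some }\z\in\mathcal C_k\},\\
\B_k'&=\{u\in H^1_0(\Omega):\ \Phi(u,\z)=0\text{ and }X(u,\z)=\eps\text{ for some }\z\in\mathcal C_k\}.
\end{align*}

Next we construct the family that links with $\B_k$. We define closed manifolds $M_\ell$, and for each $\m\in M_\ell$ a set $P(\m)\subset\R^{N+1}$ of $2^\ell$ points, each carrying a sign. Let $M_1=\mathbb S^N$, and let $P(\omega)$ consist of $\omega$ with sign $+$ and $-\omega$ with sign $-$. Let $M_{\ell+1}$ be the quotient of $\mathbb S^N\times M_\ell\times M_\ell$ by the free involution $(\omega,\m_1,\m_2)\mapsto(-\omega,\m_2,\m_1)$, and put
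$$
P([\omega,\m_1,\m_2])=\big(\omega+\tfrac14P(\m_1)\big)\cup\big(-\omega+\tfrac14P(\m_2)\big),
$$
where every point keeps its sign. By induction, $P(\m)$ lies in $B_{4/3}(0)$, consists of $2^\ell$ distinct points and has barycentre $0$. Its points are locally smooth functions of $\m$, and $\dim M_\ell=N(2^\ell-1)$. Let $\mathbf e_1$ be the first coordinate vector.

\begin{lem}\label{tree}
There is exactly one $\m_*\in M_\ell$ such that $P(\m_*)$ lies on a line parallel to $\mathbf e_1$ and has signs $-,+,\dots,-,+$ in increasing order along $\mathbf e_1$. If a tangent vector at $\m_*$ gives all the points velocities with the same component orthogonal to $\mathbf e_1$, then it is zero.
\end{lem}

\begin{proof}
For $\ell=1$ this is clear, with $\m_*=\mathbf e_1$. Suppose that $[\omega,\m_1,\m_2]$ has the stated property. The barycentres $\pm\omega$ of its two halves lie on the line, so we may take $\omega=\mathbf e_1$. One half then precedes the other, and each has an even number of points. Hence $\m_1$ and $\m_2$ have the same property, and they are determined by induction. Conversely, this choice has the required property.

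For a tangent vector as in the statement, the common orthogonal component is zero, because the barycentre is fixed. Averaging over one half shows that $\dot\omega$ is parallel to $\mathbf e_1$. As $\dot\omega$ is tangent to the sphere at $\mathbf e_1$, it vanishes. By induction $\dot\m_1=\dot\m_2=0$.
\end{proof}

From now on $k=2^\ell$. Fix a ball $B_{2r_0}(x_0)\subset\Omega$. For $L>0$ consider the diffeomorphism
$$
\Psi_L:\R^N\times\R\to\HH,\qquad\Psi_L(x,s)=\big(x_0+r_0x,\ e^{-L(2+s)}\big).
$$
It identifies chains with increasing $k$-tuples on lines parallel to $\mathbf e_1$. Let $\M$ be the set of triples $\alpha=(\m,t,e)$, where
$$
\m\in M_\ell,\qquad t:P(\m)\to[\tfrac12,\tfrac32],\qquad e\in H^-,\quad\|e\|\le\tfrac14\sqrt A .
$$
This is a compact bundle over $M_\ell$ whose fibre is a cube times a ball. Its boundary $\partial\M$ consists of the triples for which $t$ takes one of the values $\frac12,\frac32$, or $\|e\|=\frac14\sqrt A$. Note that
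\begin{equation}\label{dim}
\dim\M+\dim\mathcal C_k=\big(N(k-1)+k+m\big)+(k+N)=(N+2)k+m .
\end{equation}
Define $h_L:\M\to H^1_0(\Omega)$ by
$$
h_L(\m,t,e)=\sum_{\pi\in P(\m)}\operatorname{sign}(\pi)\,t(\pi)\,\Pi U_{\Psi_L(\pi)}+e .
$$

Let $L\to\infty$ with $k$ fixed. Distinct points of $P(\m)$ are uniformly separated. Hence, uniformly in $\m$, distinct points $y,y'\in\Psi_L(P(\m))$ satisfy
\begin{equation}\label{orth}
y^{-1}y'\to\infty,\qquad y\to\infty,\qquad\|U_y-\Pi U_y\|\to0 .
\end{equation}
Thus $|h_L|^p$ differs by $o(1)$ in $L^{q/p}$ from the sum of the $p$-th powers of the absolute values of its summands, and all mixed terms in the energy tend to zero. So
$$
J_\lambda(h_L(\m,t,e))=\sum_\pi E(t(\pi)U)+J_\lambda(e)+o(1)
$$
uniformly on $\Lambda\times\M$. The function $t\mapsto E(tU)$, $t>0$, has its strict maximum $\beta$ at $t=1$. The main term on the right is therefore at most $k\beta$ on $\M$, and at most $k\beta-c_2$ on $\partial\M$, with $c_2>0$ independent of $k$. We take $k$ so large that $2\eta_k<\min\{c_2,c_1\eps,\beta\}$. For large $L$ and all $\lambda\in\Lambda$, Lemma \ref{lower} then gives
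\begin{equation}\label{levels}
\max_{\partial\M}J_\lambda\circ h_L<k\beta-\eta_k\le\inf_{\B_k}J_\lambda,\qquad
\max_{\M}J_\lambda\circ h_L\le k\beta+\eta_k<\inf_{\B_k'}J_\lambda .
\end{equation}
Let $\Gamma_k$ be the set of continuous maps $h:\M\to H^1_0(\Omega)$ that are homotopic to $h_L$, relative to $\partial\M$, through maps whose images avoid $\B_k'$. By \eqref{levels}, $h_L\in\Gamma_k$.

\begin{Prop}\label{link}
If $L=L(k)$ is large enough, then $h(\M)\cap\B_k\ne\emptyset$ for every $h\in\Gamma_k$.
\end{Prop}

\begin{proof}
For a continuous map $h$ put
$$
\Phi_h(\alpha,\z)=\Phi(h(\alpha),\z),\qquad\mathcal K_h=\{(\alpha,\z)\in\M\times\mathcal C_k:\ X(h(\alpha),\z)\le\eps\}.
$$
Let $\mathcal O_h\subset\mathcal K_h$ be the open set where $X<\eps$ and $\alpha\notin\partial\M$. By \eqref{dim}, $\Phi_h$ maps $\mathcal O_h$ into a space of the same dimension.

\emph{Step 1. Invariance of the degree.} If $u$ ranges over a compact set and $X(u,\z)\le\eps$, then by (a) each $z_i$ stays in a compact subset of $\HH$. The bound $I\le\eps$ keeps the centres apart, so $\z$ stays in a compact subset of $\mathcal C_k$. Thus $\mathcal K_h$ is compact, and so is the corresponding set for a homotopy. Along a homotopy as in the definition of $\Gamma_k$, no zero of $\Phi_h$ in $\mathcal K_h$ has $X=\eps$. By the first part of \eqref{levels}, none has $\alpha\in\partial\M$. Hence the degree modulo two, $\deg_2(\Phi_h,\mathcal O_h,0)$, is defined and is the same for all $h\in\Gamma_k$. It suffices to show that it equals $1$ for $h=h_L$.

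\emph{Step 2. Matching the bubbles.} In the rest of the proof, limits are taken as $L\to\infty$, along arbitrary sequences of points $(\alpha,\z)\in\mathcal K_{h_L}$. Write $u=h_L(\alpha)$ and fix $i$. Since $|\langle e,U_{z_i}\rangle|\le A/4$, property (a) gives a point $y_i\in\Psi_L(P(\m))$ with $\langle U_{y_i},U_{z_i}\rangle\ge A/(8k)$. So $z_i^{-1}y_i$ stays in a compact set. Let $t_i$ and $\epsilon_i$ be the amplitude and the sign of $y_i$. By \eqref{orth}, $z_i\to\infty$ and $z_i^{-1}y\to\infty$ for the other points $y$. Consequently
\begin{equation}\label{weak}
T_{z_i}^{-1}u-\epsilon_it_iU_{z_i^{-1}y_i}\rightharpoonup0 .
\end{equation}
On the other hand, $|(-1)^iT_{z_i}^{-1}u-U|^2_{L^q(B_1(0))}\le C_1\eps$ by \eqref{w}. Weak lower semicontinuity and (b) show that, for large $L$,
$$
\epsilon_i=(-1)^i,\qquad(t_i,z_i^{-1}y_i)\in\mathcal W .
$$
By \eqref{orth} this condition determines $y_i$ uniquely, so $(t_i,y_i)$ is continuous on $\mathcal K_{h_L}$. The centres of the chain are at least $4\delta$ apart. Hence $y_1,\dots,y_k$ are distinct, and they exhaust $\Psi_L(P(\m))$. In particular $z_i^{-1}z_j\to\infty$ for $i\ne j$, and $I(\z)\to0$.

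\emph{Step 3. Computation of the degree.} On $\mathcal K_{h_L}$ define
$$
\Phi^0(\alpha,\z)=\Big(\big((-1)^i\,\Xi(t_i,z_i^{-1}y_i)\big)_i,\ \big(\langle e,\varphi_j\rangle\big)_{j\le m}\Big).
$$
By \eqref{orth} and Step 2, $\Phi_{h_L}-\Phi^0\to0$ uniformly. At a zero of the linear homotopy between these maps we therefore have $\Phi^0\to0$. This means that $t_i\to1$, $z_i^{-1}y_i\to\mathbf o$ and $e\to0$, and then $X(u,\z)\to0$. For large $L$ all these zeros lie in $\mathcal O_{h_L}$, so the two maps have the same degree.

The equation $\Phi^0=0$ says that $e=0$, $t_i=1$ and $y_i=z_i$ for all $i$. By Lemma \ref{tree} it has exactly one solution, with $\m=\m_*$, and by \eqref{orth} this solution belongs to $\mathcal O_{h_L}$. A vector in the kernel of the differential of $\Phi^0$ at this point satisfies $\dot e=0$, $\dot t_i=0$ and $\dot y_i=\dot z_i$. Since $\dot\z$ is tangent to $\mathcal C_k$, the velocities of the points of $P(\m_*)$ have the same component orthogonal to $\mathbf e_1$. Lemma \ref{tree} gives $\dot\m=0$, and then $\dot\z=0$. The zero is regular, and the degree is $1$.
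\end{proof}

We fix such an $L$ for each $k$. To obtain critical points we truncate the nonlinearity. Choose $p_0<p$, with $p_0>2$ in case (L) and $p_0>1$ in case (C). For $n\in\mathbb N$ let
$$
F_n(t)=|t|^p\quad\text{if }|t|\le n,\qquad F_n(t)=n^p+\frac p{p_0}n^{p-p_0}\big(|t|^{p_0}-n^{p_0}\big)\quad\text{if }|t|\ge n,
$$
and let $F_\infty(t)=|t|^p$. These functions are of class $C^1$, and
\begin{equation}\label{F}
0\le F_n(t)\le|t|^p,\qquad p_0F_n(t)\le tF_n'(t)\le pF_n(t).
\end{equation}
Let $J_{\lambda,n}$ be obtained from $J_\lambda$ by replacing $|u|^p$ with $F_n(u)$ in $G$. Then $J_{\lambda,n}\ge J_\lambda$. The critical points of $J_{\lambda,n}$ are the solutions of
\begin{equation}\label{Pn}
-\Delta u=(\lambda-V)u+g_n(u),\qquad g_n(u)=\tfrac1pW\,F_n'(u),\qquad u\in H^1_0(\Omega),
\end{equation}
where $W=1$ in case (L) and $W=K\ast F_n(u)$ in case (C). Let $\vartheta=p_0$ in case (L) and $\vartheta=2p_0$ in case (C). Then $\vartheta>2$, and \eqref{F} gives
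\begin{equation}\label{AR}
\Big(\frac\vartheta2-1\Big)\|u\|^2\le\vartheta J_{\lambda,n}(u)-J_{\lambda,n}'(u)u+C|u|_2^2 .
\end{equation}
For finite $n$, the nonlinear part of $J_{\lambda,n}$ is of class $C^1$ on $L^{qp_0/p}(\Omega)$, into which $H^1_0(\Omega)$ embeds compactly. So bounded Palais--Smale sequences have convergent subsequences.

For finite $n\ge\sup_\alpha|h_L(\alpha)|_\infty$ define
$$
c_{k,n}(\lambda)=\inf_{h\in\Gamma_k}\max_\M J_{\lambda,n}\circ h,\qquad\lambda\in\Lambda .
$$
This function is nonincreasing. Since $J_{\lambda,n}=J_\lambda$ on $h_L(\M)$, \eqref{levels} and Proposition \ref{link} give
\begin{equation}\label{window}
|c_{k,n}(\lambda)-k\beta|\le\eta_k\quad\text{on }\Lambda,\qquad\text{and hence}\qquad\int_\Lambda|c_{k,n}'(\lambda)|\,d\lambda\le2\eta_k .
\end{equation}

\begin{lem}\label{mono}
If $c_{k,n}$ is differentiable at an interior point $\lambda$ of $\Lambda$, then $J_{\lambda,n}$ has a critical point $u$ with
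$$
J_{\lambda,n}(u)=c_{k,n}(\lambda),\qquad|u|_2^2\le2|c_{k,n}'(\lambda)| .
$$
\end{lem}

\begin{proof}
Write $J=J_{\lambda,n}$, $c=c_{k,n}(\lambda)$ and $T=(2|c'_{k,n}(\lambda)|)^{1/2}$. Suppose that there is no such critical point. By \eqref{AR} and the compactness of bounded Palais--Smale sequences, there is $\rho>0$ such that
$$
\|J'(u)\|\ge\rho\qquad\text{if }|J(u)-c|\le\rho\text{ and }|u|_2\le T+2\rho .
$$
For each small $\rho'>0$, the quantitative deformation lemma \cite[Lemma 2.3]{Wi} gives a continuous deformation $(\mathcal D_s)_{0\le s\le1}$ of $H^1_0(\Omega)$, starting from the identity, with the following properties. The functional $J$ does not increase along it, the points with $|J-c|>2\rho'$ stay fixed, and
$$
\mathcal D_1\big(\{J\le c+\rho',\ |u|_2\le T+\rho\}\big)\subset\{J\le c-\rho'\}.
$$
By \eqref{levels} and \eqref{window} we can choose $\rho'$ so that $\max_{\partial\M}J\circ h_L<c-2\rho'$ and $c+\rho'<\inf_{\B_k'}J$.

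For small $\tau>0$ take $h\in\Gamma_k$ with $\max J_{\lambda-\tau,n}\circ h\le c_{k,n}(\lambda-\tau)+\tau^2$. Then $\max J\circ h\le c+O(\tau)\le c+\rho'$, so $\mathcal D_1\circ h\in\Gamma_k$. If $u\in h(\M)$ and $J(u)\ge c-\tau^2$, then
$$
|u|_2^2=\frac2\tau\big(J_{\lambda-\tau,n}(u)-J(u)\big)\le\frac2\tau\big(c_{k,n}(\lambda-\tau)-c\big)+4\tau\le(T+\rho)^2
$$
for small $\tau$. Therefore $\max J\circ\mathcal D_1\circ h\le c-\min\{\rho',\tau^2\}$, which contradicts the definition of $c$.
\end{proof}

\section{Local Poho\v{z}aev identities and proof of the main results}

It remains to show that the critical points of Lemma \ref{mono} do not disappear as $n\to\infty$. In this section $\lambda\in\Lambda$ is fixed, $a=\lambda-V>0$, and the value $n=\infty$ is allowed in \eqref{Pn}.

\begin{lem}\label{reg}
Every solution of \eqref{Pn} belongs to $W^{2,s}(\Omega)$ for all $s<\infty$.
\end{lem}

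\begin{proof}
In case (L) this follows from the theorem of Brezis and Kato \cite{BK}. In case (C) write $g_n(u)=H_1\,K\ast(H_2u)$, where $|H_i|\le|u|^{p-1}\in L^r$ and $r=\frac{2N}{N-\mu+2}$. For $q\le s<\infty$, the operator
$$
\varphi\mapsto(-\Delta)^{-1}\big(H_1\,K\ast(H_2\varphi)\big)
$$
has norm at most $C_s|H_1|_r|H_2|_r$ on $L^s(\Omega)$. This follows from H\"older's inequality and the mapping properties of Riesz potentials, since $\frac1s+\frac1r-\frac{N-\mu}N>0$ when $\mu\ge N-2$. If one of the $H_i$ is bounded, the same inequalities show that the operator maps $L^s$ into $L^{s'}$ for every finite $s'\ge s$ with $\frac1{s'}\ge\frac1s-\frac1N$.

Suppose that $u\in L^s$. Split each $H_i$ into a bounded function and a function that is small in $L^r$. The equation then gives $u-\mathcal Tu\in L^{s'}$, where $\mathcal T$ has norm less than one on both $L^s$ and $L^{s'}$. Hence $u\in L^{s'}$. Starting from $s=q$, we reach every finite exponent in finitely many steps. Elliptic regularity completes the proof.
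\end{proof}

\begin{lem}\label{poh}
Let $u$ solve \eqref{Pn}, let $Y\in C_c^\infty(\R^N;\R^N)$ and put $\psi=\frac1N\operatorname{div}Y$. With $\mathbf n$ the outer normal,
\begin{equation}\label{PI}
\begin{split}
&\int_\Omega\Big(\psi a+\frac12Y\cdot\nabla a\Big)u^2+\frac{N-2}{2p}\int_\Omega\psi W\big(pF_n(u)-uF_n'(u)\big)+\mathcal R\\
&\qquad=\frac12\int_{\partial\Omega}|\nabla u|^2\,Y\cdot\mathbf n+\int_\Omega\Big(\psi|\nabla u|^2-DY\nabla u\cdot\nabla u-\frac{N-2}2u\nabla\psi\cdot\nabla u\Big).
\end{split}
\end{equation}
Here $\mathcal R=0$ in case {\rm(L)}, while in case {\rm(C)}
\begin{gather*}
\mathcal R=\frac\mu{2p}\iint K(x-y)\,\Theta(x,y)\,F_n(u(x))F_n(u(y))\,dx\,dy,\\
\Theta(x,y)=\frac{\psi(x)+\psi(y)}2-\frac{(Y(x)-Y(y))\cdot(x-y)}{|x-y|^2}.
\end{gather*}
\end{lem}

\begin{proof}
Multiply \eqref{Pn} by $-Y\cdot\nabla u-\frac{N-2}2\psi u$ and integrate by parts, as Lemma \ref{reg} permits. The term $-\Delta u$ gives the right-hand side of \eqref{PI}, and $au$ gives the first integral on the left. With $F=F_n(u)$, the term $g_n(u)$ gives the second integral on the left plus
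$$
-\frac1p\int W\Big(Y\cdot\nabla F+\frac{(N-2)p}2\psi F\Big).
$$
In case (L) this vanishes, because $(N-2)p/2=N$. In case (C) it equals $\mathcal R$, because $(N-2)p/2=N-\mu/2$ and
$$
\int W\,Y\cdot\nabla F=-N\int\psi WF+\frac\mu2\iint K(x-y)\frac{(Y(x)-Y(y))\cdot(x-y)}{|x-y|^2}F(x)F(y)\,dx\,dy .
$$
To justify the last formula, replace $|x|^{-\mu}$ by $(|x|^2+\rho^2)^{-\mu/2}$, integrate by parts, symmetrize in $x$ and $y$, and let $\rho\to0$. Dominated convergence applies, since $F$ and $Y$ are Lipschitz and compactly supported.
\end{proof}

\begin{Prop}\label{nonvan}
Let $u_j\ne0$ solve \eqref{Pn} with $n=n_j\in\mathbb N\cup\{\infty\}$. If $(u_j)$ is bounded in $H^1_0(\Omega)$, then $\liminf_j|u_j|_2>0$.
\end{Prop}

\begin{proof}
Suppose that $\tau_j=|u_j|_2\to0$ along a subsequence. We may assume that $|u_j|^q\,dx$ converges weakly to a finite measure on $\overline\Omega$.

\emph{Step 1. Estimates away from a finite set.} By a cut-off we mean a function $\zeta=\zeta_0^N$ with $\zeta_0\in C^\infty(\R^N;[0,1])$. Given $\zeta$, let $\gamma_j=|u_j|_{L^q(\operatorname{supp}\zeta)}$, and put
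$$
Q_j=\int\zeta^2|u_j|^q\quad\text{in case (L)},\qquad Q_j=D(|u_j|^p,\zeta^2|u_j|^p)\quad\text{in case (C)}.
$$
Let $d=q-2$ in case (L) and $d=2p-2$ in case (C). We claim that
\begin{equation}\label{Q}
Q_j\le C_0\gamma_j^d\|\zeta u_j\|^2+C_\zeta\gamma_j^{p-1}\tau_j^2,
\end{equation}
with $C_0$ independent of $\zeta$. In case (L) this follows from the H\"older and Sobolev inequalities. In case (C), the inequality $\zeta(x)\le2^N\zeta(y)+C_\zeta|x-y|^N$ on $\overline\Omega\times\overline\Omega$ gives
\begin{equation}\label{comm}
D(f,\zeta^2h)\le2^ND(\zeta f,\zeta h)+C_\zeta|f|_1|\zeta h|_1\qquad\text{for }f,h\ge0\text{ supported in }\overline\Omega .
\end{equation}
By H\"older's inequality and $2(p-1)\le q$,
$$
\big|\zeta|u_j|^p\big|_{q/p}\le C\gamma_j^{p-1}\|\zeta u_j\|,\qquad\int|u_j|^p\le C\tau_j,\qquad\int\zeta|u_j|^p\le C\gamma_j^{p-1}\tau_j .
$$
So \eqref{Q} follows from \eqref{comm} and Proposition \ref{HLS}.

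Testing the equation with $\zeta^2u_j$ and using \eqref{F}, we get
\begin{equation}\label{cacc}
\|\zeta u_j\|^2\le C_\zeta\int_{\operatorname{supp}\zeta}u_j^2+Q_j .
\end{equation}
Let $S\subset\overline\Omega$ be the finite set of atoms of the limit measure with mass at least $(4C_0)^{-q/d}$. For $x\in\overline\Omega\setminus S$ there is a cut-off, equal to one near $x$, with $C_0\gamma_j^d\le\frac12$ for large $j$. Then \eqref{Q} and \eqref{cacc} give $\|\zeta u_j\|\le C\tau_j\to0$. Thus $u_j\to0$ in $L^q$ on compact subsets of $\overline\Omega\setminus S$. For every cut-off that vanishes near $S$ we now have $\gamma_j\to0$, and therefore
\begin{equation}\label{away}
\|\zeta u_j\|\le C_\zeta\tau_j,\qquad Q_j=o(\tau_j^2),\qquad\int\zeta^2|g_{n_j}(u_j)|=o(\tau_j).
\end{equation}
To check the last assertion, note that in case (L) the integral is at most $C\gamma_j^{q-2}\|\zeta u_j\|$. In case (C) it is at most $C_\zeta\gamma_j^{p-1}\tau_j$, by \eqref{comm} with $f=|u_j|^p$ and $h=|u_j|^{p-1}$.

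\emph{Step 2. The normalized limit is zero.} Along a subsequence, $u_j/\tau_j\rightharpoonup\bar u$ in $L^2(\Omega)$. By \eqref{away}, the convergence is strong on compact subsets of $\overline\Omega\setminus S$, and
\begin{equation}\label{lin}
\int_\Omega\bar u\,(-\Delta\varphi-a\varphi)=0
\end{equation}
for all $\varphi\in C^2(\overline\Omega)$ that vanish on $\partial\Omega$ and near $S$.

The condition near $S$ can be dropped. Indeed, cutting $\varphi$ off in the $\rho$-neighbourhood $S_\rho$ of $S$ changes the integral by at most $C\rho^{N/2-2}|\bar u|_{L^2(S_\rho)}$. This tends to zero with $\rho$, because $N\ge4$. Since $\lambda$ is not an eigenvalue, every function in $C_c^\infty(\Omega)$ has the form $-\Delta\varphi-a\varphi$ with such a $\varphi$. Hence $\bar u=0$. Returning to \eqref{cacc}, we obtain
\begin{equation}\label{o}
\|\zeta u_j\|^2+Q_j=o(\tau_j^2)
\end{equation}
for every cut-off that vanishes near $S$. If $S$ is empty, the choice $\zeta=1$ is already a contradiction.

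\emph{Step 3. The Poho\v{z}aev identity near $S$.} Fix a small $r>0$. For $y\in S$ let $\tilde y=y$ if $y\in\Omega$, and $\tilde y=y+r\mathbf n(y)$ if $y\in\partial\Omega$. Take $0\le\phi\in C_c^\infty(B_2(0))$ with $\phi=1$ on $B_1(0)$, and put
$$
Y(x)=\sum_{y\in S}\phi\Big(\frac{x-y}r\Big)(x-\tilde y),\qquad B=\bigcup_{y\in S}B_r(y).
$$
If $y\in\partial\Omega$ and $x\in\partial\Omega\cap B_{2r}(y)$, then $(x-\tilde y)\cdot\mathbf n(x)=-r+O(r^2)$. So $Y\cdot\mathbf n\le0$ on $\partial\Omega$ for small $r$. On $B$ we have $\psi=1$, $DY=\mathrm{Id}$ and $|Y|\le2r$. For small $r$, on $B\cap\Omega$ the first integrand in \eqref{PI} is therefore at least $\frac12(\min a)u_j^2$, the second is nonnegative by \eqref{F}, and the last one vanishes.

The function $\Theta$ is bounded. It vanishes when its two arguments lie in the same ball of $B$, and it is at least $1-Cr>0$ when they lie in different balls. Thus $B\times B$ contributes a nonnegative amount to $\mathcal R$.

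Choose a cut-off $\zeta$ that vanishes near $S$ and equals one near $\overline\Omega\setminus B$. All remaining parts of \eqref{PI} are bounded in absolute value by $C(\|\zeta u_j\|^2+Q_j)$. By \eqref{o}, we conclude that $\int_Bu_j^2=o(\tau_j^2)$. Estimate \eqref{o} also gives $\int_{\Omega\setminus B}u_j^2=o(\tau_j^2)$. This contradicts the definition of $\tau_j>0$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{T2}.}
Let $k$ run through the large powers of two. For almost every $\lambda\in\Lambda$, all the functions $c_{k,n}$ are differentiable at $\lambda$. For such $\lambda$ put
$$
\omega_k(\lambda)=\liminf_{n\to\infty}|c_{k,n}'(\lambda)| .
$$
By \eqref{window} and Fatou's lemma, $\int_\Lambda\omega_k\le2\eta_k$. A second application of Fatou's lemma shows that $\liminf_k\omega_k(\lambda)=0$ for almost every $\lambda\in\Lambda$. Fix such a $\lambda$ in the interior of $\Lambda$, and a sequence $k_j\to\infty$ along which $\omega_{k_j}(\lambda)$ is finite and tends to zero.

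Fix $k=k_j$. By Lemma \ref{mono}, along a sequence $n\to\infty$ there are solutions $u_{k,n}$ of \eqref{Pn} with
$$
|J_{\lambda,n}(u_{k,n})-k\beta|\le\eta_k,\qquad|u_{k,n}|_2^2\le2\omega_k(\lambda)+o(1).
$$
They are nonzero because their energy is positive, and they are bounded in $H^1_0(\Omega)$ by \eqref{AR}. Along a subsequence they converge to some $u_j$, weakly in $H^1_0(\Omega)$, strongly in $L^2(\Omega)$ and almost everywhere. Proposition \ref{nonvan} gives
\begin{equation}\label{fin}
0<|u_j|_2^2\le2\omega_{k_j}(\lambda).
\end{equation}
The functions $\frac1pF_n'(u_{k,n})$ are bounded in $L^{q/(p-1)}(\Omega)$, so they converge to $|u_j|^{p-2}u_j$ strongly in $L^{q/p}(\Omega)$. In case (C), moreover, $F_n(u_{k,n})\rightharpoonup|u_j|^p$ in $L^{q/p}(\Omega)$, and hence $K\ast F_n(u_{k,n})\rightharpoonup K\ast|u_j|^p$ in the dual space. In both cases $u_j$ solves \eqref{P}.

By \eqref{fin}, the solutions $u_j$ are nonzero and $|u_j|_2\to0$. Proposition \ref{nonvan}, with $n_j=\infty$, shows that no subsequence is bounded in $H^1_0(\Omega)$. Thus $\|u_j\|\to\infty$. Finally, testing the equation with $u_j$ shows that $J_\lambda(u_j)$ is a fixed positive multiple of $\|u_j\|^2-\int_\Omega au_j^2$. Hence $J_\lambda(u_j)\to+\infty$.

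Countably many intervals $\Lambda$ cover $(\max V,\infty)$ except for the eigenvalues of $-\Delta+V$. This proves Theorem \ref{T2}. Theorem \ref{T1} is the case $N=6$, with $\mu=4$ in (C).\hfill$\Box$

\end{document}
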